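# Minimizers of the one-phase problem with prescribed singular sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jeong recently constructed non-conical classical solutions of the one-phase problem with one isolated singularity. We prove that his solutions are unique energy minimizers whenever the model cone is minimizing and the decay is fast enough. We then prescribe much larger singular sets in every dimension $n\ge8$. Every finite subset of the unit ball of $\{0\}\times\mathbb R^{n-7}$ is the singular set of a minimizer in the unit ball of $\mathbb R^n$. So is every finite union of orbits of a compact subgroup of $O(n-7)$. If the Alt–Caffarelli weight $Q$ may be a smooth function arbitrarily close to $1$, then every closed subset occurs.

## 1. Introduction

For a positive function $Q$, the Alt–Caffarelli functional [AC] is
$$E_Q(v;O)=\int_O |\nabla v|^2+Q^2\mathbf 1_{\{v>0\}} .$$
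A *minimizer* is a function $v\ge0$ that minimizes $E_Q$ for its own boundary values. It solves
$$\Delta v=0\ \text{ in }\{v>0\},\qquad |\nabla v|=Q\ \text{ on }\partial\{v>0\}.\tag{1}$$
We write $\operatorname{Sing}(v)$ for the set of non-smooth points of the free boundary. A *regular cone* is a non-flat one-homogeneous solution $U$ on $\mathbb R^d$, with $Q\equiv1$, whose free boundary is smooth away from $0$. Put $\Omega=\{U>0\}$.

### Known results

De Silva and Jerison [DJ] found a minimizing regular cone in $\mathbb R^7$, and further ones appear in [FTW2, CV]. The singular set of a minimizer in $\mathbb R^n$ is $(n-d^*)$-rectifiable [EE], where $d^*$ is the first dimension with a singular minimizing cone. The preprint [O] announces $d^*=7$.

Jeong [J] proved the following. Let $U$ be a regular cone, let $\mu\ge1$ avoid the indicial roots, and let $\epsilon>0$. Then every small $\varphi\in C^{2,\alpha}(\partial\Omega\cap\partial B_1)$ is the trace of a function $f$ on $\partial\Omega\cap B_1$ whose spherical normal graph is the free boundary of a classical solution $u$ in $B_1\setminus\{0\}$. Moreover
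$$\|f\|_{C^{2,\alpha}_\mu},\ \|u\circ\Phi_f-U\|_{C^{2,\alpha}_\mu(\Omega\cap B_1)}\le\epsilon .\tag{2}$$
Here $\Phi_f$ is a radius-preserving diffeomorphism extending the graph map, and the norms impose decay $|x|^\mu$. These solutions inherit strict stability from $U$, but [J] does not show that they minimize.

To my knowledge, the only nonempty sets previously known to be singular sets of minimizers were affine subspaces.

### New results

Let $U$ be a minimizing regular cone. Its positive homogeneous Jacobi fields have degrees $\gamma'\le\gamma<0$, where $\gamma+\gamma'=2-d$. The two leaves of the foliation in [DJS] each approach $U$ at one of these rates (§2.1). Put $\mu_U=1$ if both rates are $\gamma$, and $\mu_U=1+\gamma-\gamma'$ otherwise. In all cases $\mu_U<d-1$.

Call $U$ *strict* if $\gamma'<\gamma$ and both rates are $\gamma$. The De Silva–Jerison cone in $\mathbb R^7$ is strict (Lemma 6).

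**Theorem A.** *Let $U$ be any minimizing regular cone and let $\mu>\mu_U$. If $\epsilon$ is small, every solution satisfying (2) is the unique minimizer of $E_1$ in $B_1$ with its boundary values.*

Since $\mu$ can always be increased, Jeong's theorem holds with "unique minimizer" in place of "classical solution" for every minimizing regular cone. No strict stability or strict minimality is needed. Minimality of $U$ is necessary, because $U$ is the blow-up of $u$.

In the next two theorems $U$ is strict, $k\ge1$ and $n=d+k$. We regard $U$ as a function of $(x,y)\in\mathbb R^d\times\mathbb R^k$ that does not depend on $y$.

**Theorem B.** *Let $\Gamma\subset O(k)$ be a compact group, possibly trivial, and let $K\subset B_1^k$ be a nonempty finite union of $\Gamma$-orbits. For all $\mu>1$ and $\epsilon>0$ there is a minimizer $u$ of $E_1$ in $B_1^n$, unique for its boundary values, with*
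$$\operatorname{Sing}(u)=\{0\}\times K,\qquad |u-U|\le\epsilon\operatorname{dist}(\cdot,\{0\}\times K)^\mu .$$

**Theorem C.** *Let $K\subset\mathbb R^k$ be any closed set. There are $Q\in C^\infty(\mathbb R^n)$, arbitrarily close to $1$ in $C^\infty$, and a minimizer $u$ of $E_Q$ in $B_1^n$, unique for its boundary values, with*
$$\operatorname{Sing}(u)=(\{0\}\times K)\cap B_1 .$$
*The blow-up at every singular point is $U$.*

Take $d=7$. For $Q\equiv1$, a minimizer in $B_1^8$ can then have any finite number of isolated singularities, each with a blow-up that is singular along a line. In $B_1^9$ the singular set can be a circle. For smooth $Q$, Cantor sets occur, and so does every Hausdorff dimension in $[0,n-7]$. I do not claim Theorem C for $Q\equiv1$.

### Sources of ideas

Jeong's construction follows Caffarelli–Hardt–Simon [CHS]. Hardt and Simon [HS] proved that the hypersurfaces of [CHS] minimize when the cone is strictly stable and strictly minimizing.

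Letting the scale of a leaf vary along the axis is an idea from Simon [Si] and Székelyhidi [Sz]. Székelyhidi constructs a minimal hypersurface with one isolated singularity and tangent cone $C\times\mathbb R$, and our doubly weighted gluing follows his approach. Simon prescribes closed singular sets by changing the ambient metric, and Liu [L] proved that those examples minimize. In Theorem C the Laplacian is unchanged, so $u$ must be exactly harmonic. Lemma 12 handles this.

## 2. Preliminaries

We use the standard theory [AC, KN, V]. Minimizers exist and are subharmonic, locally Lipschitz and non-degenerate. For Lipschitz data on Lipschitz domains they are continuous up to the boundary. Flat free boundaries are smooth with estimates, and analytic if $Q\equiv1$.

From now on we represent solutions by *signed* functions. We say that $W$ solves (1) if $\Delta W=0$ on $\{W\ge0\}$ and $|\nabla W|=Q$ on $\{W=0\}$. The actual solution is $W^+=\max(W,0)$. We extend $U$ from $\overline\Omega$ to a one-homogeneous function that is smooth off $0$, negative off $\overline\Omega$, and harmonic in a conical neighbourhood of $\overline\Omega\setminus\{0\}$.

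Write $r=|x|$. Given a Lipschitz scale function $R$, we work on $\{R>0\}$. We denote by $|f|_j(P)$ and $|f|_{j,\alpha}(P)$ the $C^j$ and $C^{j,\alpha}$ norms of $f(P+R(P)\,\cdot)$ on a small fixed ball, intersected with the domain. In estimates the ball on the right may be slightly larger. All our weights vary by bounded factors on such balls. For $U$ the scale is $R=r$.

### 2.1 The leaves

On a free boundary let $\nu$ be the inner normal and $H=\operatorname{div}\nu$. A *Jacobi field* satisfies $\Delta z=0$ in the positivity set and $(\partial_\nu+H)z=0$ on its boundary.

Let $\phi_j$ be an orthogonal basis of Robin eigenfunctions on $\Sigma=\Omega\cap\partial B_1$, with eigenvalues $\lambda_1<\lambda_2\le\cdots$. Let $\gamma_j$ be the larger root of $\gamma_j(\gamma_j+d-2)=\lambda_j$. Thus $\gamma=\gamma_1$. We extend $\phi=\phi_1>0$ to a smooth positive function on the sphere.

By [DJS, Theorem 1.1] there are global minimizers $V_{-1}^+\le U^+\le V_1^+$ with analytic free boundaries at distance $1$ from the origin. Put $V_{\pm s}=sV_{\pm1}(\cdot/s)$ for $s>0$, and $V_0=U$. The family $V_s^+$ is increasing in $s$. For $V=V_{\pm1}$ we have, in $\Omega\cap\{V>0\}$ as $r\to\infty$,
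$$V=U\pm a(r)\phi+O(r^{\gamma_V-\delta}),\qquad\gamma_V\in\{\gamma,\gamma'\},\quad 0<\delta\le1.\tag{3}$$
Here $a(r)=a_0r^{\gamma_V}$ with $a_0>0$. If $\gamma=\gamma'$, then $a(r)=(a_0\log r+a_1)r^\gamma$ is also allowed.

For $V_s$ we use the scale $R=(r^2+s^2)^{1/2}$. The regularity theory gives $|V|_j\le C_jR$ on $\{V\ge0\}$. By interpolation, (3) holds with all scale-invariant derivatives after decreasing $\delta$. The strip between the free boundaries of $U$ and $V$ has bounded width, so Taylor's formula extends (3) to all of $\{V\geq 0\}$. By extending the remainder, we make $V$ smooth on $\mathbb R^d$ and negative off the closure of its positivity set, with (3) valid in all directions.

The function $Z=\pm(V-x\cdot\nabla V)$ is a nonnegative Jacobi field. By (3), for large $r$,
$$Z\asymp\pm(V-U),\qquad |Z|_j+|V-U|_j\lesssim Z,\qquad r\partial_rZ/Z\to\gamma_V .$$
The strong maximum principle and Hopf's lemma give $Z>0$ on $\{V\ge0\}$. We modify $Z$ on a compact subset of $\{V<0\}$ so that it is positive everywhere.

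It follows that $V_s<V_{s'}$ on $\{V_s\ge0\}$ whenever $s<s'$. By compactness, on bounded sets of $(x,s)$, for each $\varepsilon>0$ and all small $\theta>0$,
$$(V_s+\theta)^+\le V_{s+\varepsilon}^+,\qquad V_s^+\le(V_{s+\varepsilon}-\theta)^+,\qquad(1+\theta)V_s^+\le V_{s+\varepsilon}^+.\tag{4}$$

### 2.2 Graphs over a profile

A *profile* is a function $W$ with $|W|_{10}\lesssim R$ and $|\nabla W|\ge\frac12$ on $\{|W|\le2c_0R\}$, for a small fixed $c_0$. Put $D=\{W>0\}$.

Choose a cutoff $\zeta$ with scale-invariant bounds, equal to $1$ on $\{|W|\le c_0R\}$ and supported in $\{|W|\le2c_0R\}$. Let $X=\zeta\nabla W/|\nabla W|^2$. For $W=U$ we may replace $\nabla U$ here by its component tangent to the spheres. In both cases $X\cdot\nabla W=\zeta$.

For $|z|_1\ll R$, let $\Phi_z(P)$ be the image of $P$ under the flow of $-X$ at time $z(P)$. Define $W\oplus z$ by
$$(W\oplus z)\circ\Phi_z=W+(1-\zeta)z .$$
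Its positivity set is $\Phi_z(D)$, and its positive part depends only on $z|_{\overline D}$. Set
$$\mathcal N(z)=\Big(\Delta(W\oplus z)\circ\Phi_z\big|_{\overline D},\ \ \tfrac12\big(|\nabla(W\oplus z)|^2-1\big)\circ\Phi_z\big|_{\partial D}\Big).$$
For such pairs $e=(e_1,e_2)$, put
$$[e]=R^2|e_1|_{0,\alpha}+R|e_2|_{1,\alpha},\qquad [e]_0=R^2|e_1|_0+R|e_2|_0.$$

**Lemma 1.** *The following hold when the norms on the right are small compared with $R$.*

(a) *$W\oplus z$ is increasing in $z$. For $2\le j\le9$, the relation $W\oplus z=W+w$ determines each of $z,w$ from the other, with*
$$|w|_j\lesssim|z|_j,\qquad |z|_j\lesssim|w|_j,\qquad |z-w|_{j-1}\lesssim|w|_j^2/R.$$

(b) *$\mathcal N(z)=\mathcal N(0)+Lz+\mathcal Q(z)$, where*
$$Lz=\big(\Delta z-zX\cdot\nabla\Delta W,\ \nabla W\cdot\nabla z-z\nabla^2W(X,\nabla W)\big),$$
$$[\mathcal Q(z)-\mathcal Q(z')]\lesssim R^{-1}(|z|_{2,\alpha}+|z'|_{2,\alpha})|z-z'|_{2,\alpha},$$
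$$[\mathcal Q(z+z')-\mathcal Q(z)-\mathcal Q(z')]_0\lesssim R^{-1}|z|_2|z'|_2 .$$
*If $W$ solves (1) with $Q\equiv1$, then $\mathcal N(0)=0$ and $Lz=(\Delta z,\partial_\nu z+Hz)$.*

*Proof.* Rescale to $R=1$. Along a path $z_s$, the function $u_s=W\oplus z_s$ satisfies
$$\dot u_s\circ\Phi_{z_s}=\big(1-\zeta+(X\cdot\nabla u_s)\circ\Phi_{z_s}\big)\dot z_s .$$
The bracket equals $1$ at $z=0$ and is always close to $1$. This gives monotonicity and the formula for $L$.

At each point, $W\oplus z=W+w$ is a scalar equation of the form $z=w\circ\Phi_z+O(z^2)$. The implicit function theorem gives the rest of (a).

By the chain rule, the two components of $\mathcal N(z)(P)$ are $C^7$ functions of $P$ and, respectively, the 2-jet and the 1-jet of $z$ at $P$. Taylor's formula gives (b). ∎

### 2.3 Comparison

In this subsection $v\in C(\overline O)$ minimizes $E_Q$ in a bounded open set $O$. The weight $Q$ is continuous, and $q_-\le Q\le q_+$ for positive constants $q_\pm$.

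The minimizers of $E_1$ with given data form a compact subset of $L^2$ that is closed under $\max$ and $\min$. Hence there are a largest and a smallest one. A global minimizer such as $V_s^+$ is the only minimizer with its data in any bounded Lipschitz domain [DJS, Proposition 2.3].

**Lemma 2.** *Let $M$ be the largest minimizer of $E_1$ for some Lipschitz data in a Lipschitz domain containing $O$. If $v/q_-\le M$ on $\partial O$, then $v/q_-\le M$ in $O$. If $M$ is the smallest minimizer and $v/q_+\ge M$ on $\partial O$, then $v/q_+\ge M$ in $O$.*

*Proof.* Put $\hat v=v/q_-$. Since $Q\ge q_-$, minimality of $v$ gives $E_1(\hat v;O)\le E_1(\min(\hat v,M);O)$. Hence $E_1(\max(\hat v,M);O)\le E_1(M;O)$. So $\max(\hat v,M)$, extended by $M$, is a minimizer and must equal $M$. The other case is symmetric. ∎

Call $w\in C^2(\overline O)$ a *strict supersolution* if $\Delta w<0$ on $\{w\ge0\}$ and $|\nabla w|<Q$ on $\{w=0\}$. Reverse both strict inequalities to define a *strict subsolution*.

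**Lemma 3 (sliding).** *Let $w_s$, $s\in[0,1]$, be a $C^2(\overline O)$-continuous family of strict supersolutions with $v\le w_s^+$ on $\partial O$. If $v\le w_s^+$ in $O$ for one $s$, then this holds for all $s$. The analogous statement holds for subsolutions.*

*Proof.* The set of good $s$ is closed, and we show that it is open. There is $\theta>0$ such that the two strict inequalities hold on $\{w_s\ge-\theta\}$ and $\{|w_s|\le\theta\}$, respectively.

For $s$ near a good parameter, $w=w_s$ satisfies $v\le(w+\theta)^+$. Put $f=(v-w^+)^+\in H_0^1(O)$. Then $w>-\theta$ on $\{f>0\}$. Considering separately $w>0$ and $w\le0$ on this set gives
$$0\ge E_Q(v)-E_Q(v-f)\ge2\int\nabla w\cdot\nabla f=-2\int f\Delta w .$$
Hence $f=0$.

For subsolutions we have $v\ge w-\theta$, and we take $f=(w-v)^+$. On $\{f>0,\ v=0\}$ we have $|\nabla w|>Q$. Therefore
$$0\ge E_Q(v)-E_Q(v+f)\ge-2\int\nabla w\cdot\nabla f=2\int f\Delta w,$$
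and again $f=0$. ∎

### 2.4 Barriers

Call $\psi$ a *barrier of size $g>0$ for $W$* if
$$|\psi|_3\le Cg,\qquad R^2\Delta\psi\le-cg\ \text{ on }\overline D,\qquad R(\partial_\nu+H)\psi\le-cg\ \text{ on }\partial D .$$
This property persists under changes of $W$ and $\psi$ that are small in $|\cdot|_3$ relative to $R$ and $g$, respectively.

**Lemma 4.** *Let $V=V_{\pm1}$, and let $\kappa\ne0$ satisfy $\kappa+d-2+2\gamma_V>0$. Then $V$ has a barrier $\psi$ of size $R^\kappa Z$. If $\kappa<0$, then $\psi\asymp R^\kappa Z$.*

*Proof.* For $\psi=Zh$ we have $\Delta\psi=Z\mathcal Ah$ and $(\partial_\nu+H)\psi=Z\partial_\nu h$, where $\mathcal A=\Delta+2\nabla\log Z\cdot\nabla$.

Let $f=-r^\kappa/\kappa-\varepsilon r^{\kappa-1}V$. On $\partial D$ we have $|\partial_\nu r|=Z/r\to0$. Hence, as $r\to\infty$,
$$\mathcal Af=-\big(\kappa+d-2+2\gamma_V+O(\varepsilon)+o(1)\big)r^{\kappa-2},\qquad\partial_\nu f=-(\varepsilon+o(1))r^{\kappa-1}.$$
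Fix $\varepsilon$ small. Then $f$ satisfies the required inequalities for $r\ge r_0$, and $f$ is comparable to $-r^\kappa/\kappa$ there.

Choose $\lim_{r\to\infty}f<s_0<s_1<\min_{r=r_0}f$. Let $\Xi$ be smooth, concave and nondecreasing, equal to the identity below $s_0$ and constant above $s_1$. Extend $h_1=\Xi(f)$ by that constant to $B_{r_0}$. Then $\mathcal Ah_1\le0$ and $\partial_\nu h_1\le0$, and $h_1=f$ outside some ball $B_{r_1}$.

We have $\mathcal A(V/Z)=0$ and $\partial_\nu(V/Z)=1/Z$. So for $M$ large and then $M'$ large, $h_2=-e^{Mx_1}-M'V/Z$ satisfies $\mathcal Ah_2<0$ and $\partial_\nu h_2<0$ in $\overline B_{r_1}$. Take $h=h_1+\varepsilon'\chi h_2$, where $\chi\in C_c^\infty$ equals $1$ on $B_{r_1}$ and $\varepsilon'$ is small. ∎

**Lemma 5.** *Let $W$ satisfy the profile bounds up to order $4$ and solve (1), with $|Q-1|+R|\nabla Q|$ small. Let $\psi$ be a barrier of size $g$. Wherever $sg/R>0$ is small, $W+s\psi$ is a strict supersolution and $W-s\psi$ is a strict subsolution. The two inequalities hold with margins $csg/R^2$ and $csg/R$.*

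*Proof.* A point with $W\pm s\psi\ge0$ lies within $O(sg)$ of $\overline D$. Both $\Delta W$ and $\nabla\Delta W$ vanish on $\overline D$. So at that point $\Delta W=O(s^2g^2/R^3)$, while $\Delta\psi\le-cg/(2R^2)$.

At a zero of $W\pm s\psi$, expand from the nearest point of $\partial D$, where $W_{\nu\nu}=-QH$. This gives
$$|\nabla(W\pm s\psi)|-Q=\pm s\big(\partial_\nu\psi+H\psi+\psi\,\partial_\nu Q/Q\big)+O(s^2g^2/R^2).\qquad∎$$

If $\gamma'<-b<\gamma$ and $\varepsilon$ is small, direct computation shows that
$$G_0=r^{-b}\phi\,(1-\varepsilon U/r)$$
is a positive barrier of size $r^{-b}$ for $U$.

**Lemma 6.** *The De Silva–Jerison cone in $\mathbb R^7$ is strict.*

*Proof.* We use two known facts.

- The cone is strictly stable [FTW1, Theorem 1.1], so $\gamma'<\gamma$.
- The minimality proof in [DJ], refined in [FTW2], constructs a continuous viscosity subsolution $\underline W$ and supersolution $\overline W$ on $\mathbb R^7$ with $0\le\underline W\le U^+\le\overline W$. Here $\underline W\not\equiv0$ vanishes near $0$, and $\overline W(0)>0$. Outside a compact set both are smooth up to their free boundaries, on which $|\nabla\overline W|<1$ and $|\nabla\underline W|>1$, respectively.

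Suppose that $V_1$ has rate $\gamma'$. Let $s\ge0$ be maximal with $V_s^+\le\overline W$. It is finite because $V_s(0)\to\infty$. The gradient inequality shows that $\overline W\not\equiv V_s$ on the connected set $\{V_s>0\}$. By the strong maximum principle, Hopf's lemma and $\overline W(0)>0$, we get $V_s<\overline W$ on $\{V_s\ge0\}$.

By Lemma 5 there is $A$ such that $V_{s'}-\theta G_0$ is a strict subsolution in $\{r\ge A\}$ for all $s'\in[s,s+1]$ and $\theta\in(0,1]$. Choose $s_1\in(s,s+1]$ so that $V_{s'}<\overline W$ on $\{V_{s'}\ge0\}\cap\overline B_A$ for all $s'\in[s,s_1]$.

Since $V_{s'}-U=O(r^{\gamma'})=o(G_0)$, we have $V_{s'}-\theta G_0<U$ near infinity. As $s'$ increases from $s$ to $s_1$, a first contact with $\overline W$ would therefore occur at a finite point with $r>A$. This is impossible for a viscosity supersolution. Letting $\theta\to0$ gives $V_{s_1}^+\le\overline W$, a contradiction.

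For $V_{-1}$, take $s$ maximal with $\underline W\le V_{-s}^+$, and use the supersolutions $V_{-s'}+\theta G_0$ in the same way. ∎

## 3. Proof of Theorem A

Put $\kappa=\mu-1$. The condition $\mu>\mu_U$ says that $\kappa>0$ and that Lemma 4 applies to both leaves.

Extend $u\circ\Phi_f-U$ in the angular variable. By (2), this gives a signed representative $u$ with $|u-U|_2\lesssim\epsilon r^{1+\kappa}$. Use the field $X$ tangent to the spheres, so that $\oplus$ acts on each sphere separately. Then
$$u=U\oplus z,\qquad|z|_2\lesssim\epsilon r^{1+\kappa},\qquad\mathcal N(z)=0 .$$
Let $v$ be any minimizer with the boundary values of $u^+$.

Take $\psi$ from Lemma 4 for $V_1$. For $0<t\le1$ put
$$Z_t=tZ(\cdot/t),\qquad S_t=V_t+\theta t^{1+\kappa}\psi(\cdot/t).$$
Fix $\Lambda$ large, put $t_0=1/(4\Lambda)$, and then fix $\theta$ small. By Lemma 5, $S_t$ is a strict supersolution in $\overline B_1$, with margins $c\theta R^{\kappa-2}Z_t$ and $c\theta R^{\kappa-1}Z_t$. For $\Lambda t\le r\le1$, Lemma 1(a) gives $S_t=U\oplus a_t$ with $a_t>0$ and $|a_t|_2\lesssim Z_t$.

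Let $\chi_t=\chi(r/\Lambda t)$ vanish for $r\le2\Lambda t$ and equal $1$ for $r\ge3\Lambda t$. For $t\le t_0$ define
$$w_t=S_t\ \text{ for }r\le2\Lambda t,\qquad w_t=U\oplus(a_t+\chi_tz)\ \text{ for }r\ge\Lambda t .$$
The pair $\mathcal N(\chi_tz)$ is supported in $2\Lambda t\le r\le3\Lambda t$, where $r\le C_\Lambda Z_t$. Lemma 1(b) gives
$$[\mathcal N(a_t+\chi_tz)-\mathcal N(a_t)]_0\le[\mathcal N(\chi_tz)]_0+Cr^{-1}|a_t|_2|z|_2\le C_\Lambda\epsilon\,r^\kappa Z_t .$$
For $\epsilon\ll\theta$, every $w_t$ is therefore a strict supersolution. On $\partial B_1$ we have $w_t\ge u$, because $a_t>0$.

By (4), $u^+\le V_{t_0/2}^+$ on $\partial B_1$. Lemma 2 and (4) then give $v\le V_{t_0/2}^+\le w_{t_0}^+$ in $B_1$. By Lemma 3, $v\le w_t^+$ for all $t\in(0,t_0]$. Letting $t\to0$ gives $v\le u^+$.

For the reverse inequality, take $\psi$ for $V_{-1}$ and repeat the argument with the subsolutions $V_{-t}-\theta t^{1+\kappa}\psi(\cdot/t)$, for which $a_t<0$. ∎

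## 4. A minimality criterion

From now on $U$ is strict. We normalize $\phi$ so that $V_{-1}=U-r^\gamma\phi+O(r^{\gamma-\delta})$.

Let $t:\mathbb R^k\to[0,\eta]$ be continuous and smooth where it is positive, with $t^{i-1}|\nabla^it|\le\eta$ there for $1\le i\le4$. Put $R=(r^2+t(y)^2)^{1/2}$. Call $u$ *$\eta$-modelled* on $t$ if, at every point $P_0=(x_0,y_0)$ of its domain with $R(P_0)>0$,
$$|u-V_{-t(y_0)}|_4(P_0)\le\eta R(P_0).$$
We set $u=0$ on $\{R=0\}$.

Fix $b$ with $\gamma'<-b<\gamma$. Lemma 4 with $\kappa=-b-\gamma$ gives a positive barrier $G_1$ of size $R^{-b}$ for $V_{-1}$. By its construction, a multiple of $G_1$ equals $G_0+O(r^{-b-\delta})$. We may therefore arrange that $G_1=G_0$ for large $r$. Define
$$G(x,y)=t(y)^{-b}G_1(x/t(y)),$$
with $G=G_0$ where $t=0$.

The $y$-derivatives of $G$ are supported in $r\lesssim t$ and have relative size $O(\eta)$. Thus $G\asymp R^{-b}$, and for small $\eta$ it is a barrier of size $R^{-b}$ for every $\eta$-modelled function, with uniform constants.

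Write $C_L=B_A^d\times B_L^k$.

**Lemma 7 (localization).** *Given $S,A,T,\varepsilon>0$, there is $L$ with the following property. Let $|s|\le S$, let $v$ be as in §2.3 with $O\subset C_L$, and put $\partial'O=\partial O\cap\{|y|<L\}$.*

(a) *If $v/q_-\le T$ in $O$ and $v/q_-\le V_s^+$ on $\partial'O$, then $v/q_-\le V_{s+\varepsilon}^+$ on $\overline O\cap\{y=0,\ r\le A/2\}$.*

(b) *If $v/q_+\ge V_s^+$ on $\partial'O$, then $v/q_+\ge V_{s-\varepsilon}^+$ on the same set.*

*Proof.* By monotonicity in $s$ and a finite grid of values, it suffices to treat one $s$. Let $e_0=E_1(V_s^+;B_A^d)$.

For (a), let $M_l$ be the largest minimizer of $E_1$ in $C_l$ with data $V_s^++T(|y|-l+1)^+$. Then $M_l\ge V_s^+$. Using the data as a competitor gives
$$E_1(M_l;C_l)\le e_0|B_l^k|+Cl^{k-1}.$$
For almost every $|y|<l-1$, the slice energy $e(y)=E_1(M_l(\cdot,y);B^d_A)$ is at least $e_0$. Hence some unit ball $B_1(y_l)\subset B_{l/2}^k$ satisfies
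$$\int_{B_1(y_l)}(e(y)-e_0)\,dy\le C/l.$$

Since $V_s^+$ is the unique minimizer in $B_A^d$, every minimizing sequence converges to it in $L^2$. Together with Poincaré's inequality, this gives, for every $\theta>0$,
$$\|M_l(\cdot,y)-V_s^+\|_{L^2}^2\le\theta+C_\theta(e(y)-e_0).$$
So $M_l(\cdot,y_l+\cdot)\to V_s^+$ in $L^2(C_1)$. The convergence is locally uniform by the interior estimates. By non-degeneracy, these functions eventually vanish on each compact subset of $C_1\cap\{V_s<0\}$. The strict ordering of the leaves now gives $M_l(\cdot,y_l)\le V_{s+\varepsilon}^+$ on $\overline B_{A/2}$ for some $l$.

Take $L=2l$, and apply Lemma 2 to $v$ and $M_l(\cdot,y_l+\cdot)$ on the intersection of their domains. This proves (a).

For (b), argue in the same way with the smallest minimizer with data $V_s^+\min(1,l-|y|)$. It lies below $V_s^+$ and vanishes on the ends of the cylinder. ∎

**Proposition 8.** *There is $\eta>0$ with the following property. If $u$ is $\eta$-modelled and solves (1) in $B_{3/2}\cap\{R>0\}$, and $\|Q-1\|_{C^1}\le\eta$, then $u^+$ is the unique minimizer of $E_Q$ in $B_1$ with its boundary values.*

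*Proof.* Let $v$ be a minimizer with these boundary values, and put $q_\pm=1\pm\eta$. By Lemma 5, fix $\Lambda\ge1$ such that $u+sG$ and $u-sG$ are a strict supersolution and a strict subsolution on $\overline B_1\cap\{R\ge\Lambda\sigma/2\}$ whenever $0<s\le\sigma^{1+b}$. Consider the statement
$$(u-\sigma^{1+b}G)^+\le v\le(u+\sigma^{1+b}G)^+\quad\text{on }\overline B_1\cap\{R\ge\Lambda\sigma\}.\tag{$P_\sigma$}$$
It is vacuous for large $\sigma$. We show that $(P_\sigma)$ implies $(P_{\sigma/2})$. Letting $\sigma\to0$ then gives $v=u^+$.

Assume $(P_\sigma)$ and rescale so that $\sigma=1$. Call the rescaled ball $B'$. Since $v$ is subharmonic and $v\le C\Lambda$ on $\partial(B'\cap\{R<\Lambda\})$, we have
$$v\le C(R+\Lambda)\quad\text{in }B'.\tag{5}$$

We claim that
$$(u-2^{-1-b}G)^+\le v\le(u+2^{-1-b}G)^+\quad\text{on }\overline{B'}\cap\{\Lambda/2\le R\le\Lambda\}.\tag{6}$$
Fix a point $(x_0,y_0)$ of this shell, translate $y_0$ to $0$, and put $s_0=-t(0)\in[-\Lambda,0]$. On the shell $2^{-1-b}G\ge c_1>0$. We choose constants in the following order, independently of $\sigma$ and of the point.

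1. Choose $\varepsilon<1/3$ so that $|V_{s\pm3\varepsilon}-V_s|\le c_1/2$ on $\overline B_\Lambda$ for all $s\in[-\Lambda,0]$.
2. Choose $A\ge2\Lambda$ so that $\pm(V_{s\pm\varepsilon}-V_s)\ge2G$ on $\{r=A\}$ for these $s$. This is possible by strictness: $V_s-U=m(s)r^\gamma\phi+O(r^{\gamma-\delta})$ with $m$ continuous and strictly increasing, whereas $G\lesssim r^{-b}=o(r^\gamma)$.
3. By (5), choose $T$ with $2v\le T$ on $\{R\le A+\Lambda+1\}$. Take $L$ from Lemma 7 with $S=\Lambda+1$.
4. Take $\eta$ small.

Since $t$ is $\eta$-Lipschitz, $u-V_{s_0}\to0$ uniformly on $O=B'\cap C_L$ as $\eta\to0$. It follows that
$$V_{s_0-\varepsilon}^+\le v\le V_{s_0+\varepsilon}^+\quad\text{on }\partial'O.$$
On $\{r=A\}$ this comes from $(P_1)$ and the choice of $A$. On $\partial B'$ it comes from $v=u^+$ and (4).

By (4) again, $v/q_-\le V_{s_0+2\varepsilon}^+$ and $v/q_+\ge V_{s_0-2\varepsilon}^+$ on $\partial'O$. Lemma 7 gives $V_{s_0-3\varepsilon}^+\le v\le V_{s_0+3\varepsilon}^+$ at $(x_0,0)$. This proves (6).

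Now apply Lemma 3 in $B'\cap\{R>\Lambda/2\}$ to the families $u\pm sG$, $2^{-1-b}\le s\le1$. The boundary inequalities follow from (6) and from $v=u^+$ on $\partial B'$. The case $s=1$ follows from (6) and $(P_1)$. We obtain $(P_{1/2})$. ∎

## 5. Linear theory

**Lemma 9.** *Let $W$ be an $\eta$-modelled profile on $\mathbb R^n\cap\{R>0\}$, with $\eta$ small. If $[e]\le R^{-b}$, there is a unique solution $z=\mathcal Ge$ of $Lz=e$ with $R^bz$ bounded. It satisfies $|z|_{2,\alpha}\lesssim R^{-b}$.*

*Proof.* The coefficients of $L$ are $O(\eta)$-close, in scale-invariant terms, to those of $(\Delta,\partial_\nu+H)$. Since $G$ is a barrier, the equation for $w=z/G$ has the form
$$R^2\Delta w+R\,B\cdot\nabla w-c_1w=f,\qquad R\partial_\nu w-c_2w=g,$$
with $B,f,g$ bounded and $c_1,c_2\ge c>0$.

Suppose $w$ is a bounded solution. Choose $P$ with $w(P)>\sup w-\varepsilon^2$. For small $\varepsilon$, the function $w-\varepsilon|\cdot-P|^2/R(P)^2$ has a local maximum in $\overline D$ near $P$. The equation or the boundary condition there gives
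$$\sup w\le C(\sup|f|+\sup|g|+\varepsilon).$$
The same applies to $-w$. This proves uniqueness and the sup bound.

For existence, exhaust $D$ by bounded regular domains that agree with $D$ on increasing compact subsets of $\{R>0\}$. On their boundaries extend $c_2\ge c$ and cut off $g$. These oblique problems are solvable [GT, Theorem 6.31], with a uniform sup bound. Local Schauder estimates give a convergent subsequence and the stated estimate. ∎

For the rest of this section $W=U$, $t\equiv0$, $\mathcal C=\Omega\times\mathbb R^k$, and $-\gamma<b<(d-2)/2$. For a function $q(y)$ define the formal series
$$\mathcal J_j[q]=\sum_{i\ge0}a_{ji}\,r^{\gamma_j+2i}\phi_j\,\Delta_y^iq,\qquad a_{j0}=1,\quad a_{ji}=\frac{-a_{j,i-1}}{2i(2i+2\gamma_j+d-2)} .$$
If $q$ is a polynomial, the sum is finite and is a Jacobi field on $\mathcal C$.

**Lemma 10.** *Let $z$ be a Jacobi field on $\mathcal C\cap B_1$ with $|z|\le r^{-b}$, and write $z=\sum z_j(r,y)\phi_j$. The limits $c_j=\lim_{r\to0}r^{-\gamma_j}z_j$ exist and are smooth for $|y|<1/2$. For every $N$,*
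$$z=\sum_{\gamma_j+2i<N}a_{ji}\,r^{\gamma_j+2i}\phi_j\,\Delta^i_yc_j+O(r^N)\quad\text{in }\mathcal C\cap B_{1/4}.$$
*The bounds on the remainder and on the derivatives of $c_j$ are independent of $z$.*

*Proof.* Test the inequalities for $G_0$ with $f^2/G_0$ on each slice. For $f$ compactly supported away from the axis this gives
$$\int_{\mathcal C}|\nabla f|^2-\int_{\partial\mathcal C}Hf^2\ge\int_{\mathcal C}|\nabla_yf|^2+c\int_{\mathcal C}f^2/r^2 .$$
If $f=\chi z'$ with $z'$ a Jacobi field, the left side equals $\int z'^2|\nabla\chi|^2$. If $z'=O(r^{-b})$, cutting off at $r\sim s$ costs $O(s^{d-2-2b})\to0$. So $\chi$ need not vanish near the axis.

Apply this to iterated difference quotients of $z$ in $y$. By induction, $\int|\partial_y^\beta z|^2/r^2\le C_\beta$ on smaller balls. Sobolev embedding in $y$ bounds the same integral on each slice. Local elliptic estimates then give $|\partial_y^\beta z|\le C_\beta r^{-(d-2)/2}$.

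Let $\Pi_j$ be the projection onto the span of $\{\phi_l\}_{l\ge j}$, and put $n_\beta(r,y)=\|\Pi_j\partial_y^\beta z\|_{L^2(\Sigma)}$. Where $n_\beta>0$,
$$\partial_r^2n_\beta+\frac{d-1}r\partial_rn_\beta-\frac{\lambda_j}{r^2}n_\beta\ge-\|\Pi_j\Delta_y\partial_y^\beta z\|_{L^2(\Sigma)} .$$
Suppose all $n_\beta$ are $O(r^s)$ with $s\ge-(d-2)/2$. Let $s\le s'\le s+2$ and $s'<\gamma_j$. Comparison with $Cr^{s'}+\varepsilon r^{2-d-\gamma_j}$, followed by $\varepsilon\to0$, shows that all $n_\beta$ are $O(r^{s'})$. By iteration, $n_\beta=O(r^s)$ for every $s<\gamma_j$.

Thus $f_j=r^{-\gamma_j}z_j$ and its $y$-derivatives are $O(r^{-\varepsilon})$ for all $\varepsilon>0$. They satisfy
$$\partial_r(r^M\partial_rf_j)=-r^M\Delta_yf_j,\qquad M=d-1+2\gamma_j>1.$$
The growth bound forces $r^M\partial_rf_j\to0$ as $r\to0$. Integrating repeatedly from $0$ gives the existence of $c_j$ and the expansion of each mode.

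Finally, if $\gamma_j>N$, the Jacobi field $\Pi_jz$ is $O(r^N)$ in $L^2(\Sigma)$. By local estimates it is $O(r^N)$ pointwise. ∎

Let $K$ and $\Gamma$ be as in Theorem B, and let $\rho=\operatorname{dist}(\cdot,\{0\}\times K)$. "Invariant" means $\Gamma$-invariant, and cutoffs are made invariant by averaging. We use the following fact.

**(I)** *The $M$-jets along $K$ of invariant smooth functions form a finite-dimensional space, and each is the jet of an invariant polynomial.*

Indeed, such a jet is determined by its value at one point of each orbit. By Weierstrass approximation and averaging, the jets of invariant polynomials form a dense subspace, which must be the whole space.

**Lemma 11.** *Let $\lambda>0$ lie outside $\{\gamma_j+l:\ j\ge1,\ l\in\mathbb N_0\}$. There is a linear operator $\mathcal S$ with the following property. If $e$ is invariant, supported in a fixed ball, and $[e]\le\rho^\lambda(r/\rho)^{-b}$, then $\mathcal Se$ is invariant, $L\mathcal Se=e$ on $\mathcal C$, and on bounded sets*
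$$|\mathcal Se|_{2,\alpha}\lesssim\rho^\lambda(r/\rho)^{-b}.$$

*Proof.* Take a dyadic partition of unity $\chi_i$ with $\rho\asymp\rho_i=2^{-i}\lesssim1$ on $\operatorname{supp}\chi_i$. The function $z^i=\mathcal G(\chi_ie)$ is invariant and satisfies $|z^i|\lesssim\rho_i^{\lambda+b}r^{-b}$. It is a Jacobi field for $\rho<c\rho_i$. By Lemma 10 and scaling, its coefficients $c^i_j$ are invariant and satisfy $|\nabla^lc_j^i|\lesssim\rho_i^{\lambda-\gamma_j-l}$ on $K$.

For each $j$ with $\gamma_j<\lambda$, apply (I) with $M=\lfloor\lambda-\gamma_j\rfloor$. Choose a basis of the jet space adapted to the filtration by order of vanishing along $K$. Represent it by invariant polynomials $q_{jm}$, vanishing to order $l_{jm}\le M$.

Write the jet of $c_j^i$ as $\sum_mA^i_{jm}q_{jm}$. The coefficient $A^i_{jm}$ depends only on derivatives of order at most $l_{jm}$. Hence, on bounded sets,
$$|A^i_{jm}|\lesssim\rho_i^{\lambda-\gamma_j-l_{jm}},\qquad|\mathcal J_j[q_{jm}]|\lesssim r^{\gamma_j}\rho^{l_{jm}} .$$

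Put $\tilde z^i=z^i-\sum_{j,m}A^i_{jm}\mathcal J_j[q_{jm}]$. Since $\gamma_j>-b$, these estimates give, for some $\varepsilon>0$,
$$|\tilde z^i|\lesssim\rho^\lambda(r/\rho)^{-b}(\rho_i/\rho)^\varepsilon\qquad\text{for }\rho\gtrsim\rho_i .$$

For $\rho<c\rho_i$, the function $\tilde z^i$ is a Jacobi field bounded by $C\rho_i^{\lambda+b}r^{-b}$. All derivatives of its $j$-th coefficient of order less than $\lambda-\gamma_j$ vanish on $K$. Decrease $\varepsilon$ so that $[\lambda,\lambda+\varepsilon]$ contains no number $\gamma_j+l$. Lemma 10 with $N=\lambda+\varepsilon$, centred at the points of $K$, gives
$$|\tilde z^i|\lesssim\rho^\lambda(r/\rho)^{-b}(\rho/\rho_i)^\varepsilon\qquad\text{for }\rho\le c\rho_i/4 .$$

So $\mathcal Se=\sum_i\tilde z^i$ converges with the required bound. Schauder estimates give the derivatives. ∎

## 6. The gluing construction and Theorem B

We treat Theorems B and C together. The parameter $\varepsilon$ tends to $0$, and implicit constants do not depend on it.

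**Case B.** Let $\ell=\min(\operatorname{dist}(y,K),1)$. There is a smooth invariant function $p\asymp\ell^2$ that is a polynomial for $|y|\le7$ and constant for $|y|\ge8$.

To obtain it, take an invariant smooth function equal to $\ell^2$ near $K$ and positive elsewhere. Approximate it in $C^2(\overline B_8)$ by invariant polynomials. By (I), a small correction makes their 1-jets vanish on $K$. Then interpolate to a constant in $7\le|y|\le8$.

Fix an integer $m\ge6$ with $a=2m/(1-\gamma)\ge\max(\mu,2)$. Put
$$t=\varepsilon p^{a/2},\qquad\rho=\operatorname{dist}(\cdot,\{0\}\times K),\qquad\tau=\varepsilon\rho^a,\qquad\mathcal O_s=\{r<s,\ |y|<s\}.$$
All objects in this case are invariant.

**Case C.** Choose a smooth $h_0:\mathbb R^k\to[0,1]$ with bounded derivatives and zero set $K$. Put
$$h=\varepsilon h_0,\qquad t=\tau=e^{-1/h},\qquad\ell=\rho=h^2,\qquad\mathcal O_s=\{r<sh^3\},$$
with $t=0$ on $K$.

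In both cases $|\nabla^i\log t|\lesssim\ell^{-i}$, and $t$ satisfies the conditions of §4 with $\eta=o(1)$. On $\mathcal O_7$ we have
$$t\lesssim\tau\lesssim R\lesssim\rho,\qquad\sup\tau/\rho\to0,\qquad t^s\ell^{-i}\lesssim\tau^s\rho^{-i}\quad(s\ge1-\gamma).\tag{7}$$
Here and in Step 1, orders of differentiation are at most $10$ in Case B and arbitrary in Case C.

### Step 1. An approximate solution

In Case B, $t^{1-\gamma}=\varepsilon^{1-\gamma}p^m$ is a polynomial on $\mathcal O_7$. Put $J=\mathcal J_1[t^{1-\gamma}]$.

In Case C, let $J$ be a Borel sum of the same series. For $i\ge1$ its $i$-th term is $O(t^{1-\gamma}r^\gamma(r/\rho)^{2i})$ with all scale-invariant derivatives, uniformly in $\varepsilon$. Multiply that term by a cutoff $\chi(r/\theta_i\rho)$, where $\chi=1$ near $0$ and $\theta_i\downarrow0$ sufficiently fast, independently of $\varepsilon$.

In both cases $J$ is $\phi$ times a function of $(r,y)$. It therefore satisfies the Robin condition on $\partial\mathcal C$ exactly. Write $J=t^{1-\gamma}r^\gamma\phi+J'$. Let $F$ be the function of the same form that equals $-\Delta J$ on $\mathcal C$. For $r\ge t/4$ and every $N$,
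$$|J'|_j\lesssim\tau^{1-\gamma}r^\gamma(r/\rho)^2,\qquad r^2|F|_j\le C_{j,N}\,\tau^{1-\gamma}r^\gamma(r/\rho)^N.\tag{8}$$
In Case B, $F=0$.

Define
$$W=U+\chi_0\,(V_{-t(y)}-U)-\chi_1J' .$$
In Case B, $\chi_0$ equals $1$ for $r\le5$ and $0$ for $r\ge6$. In Case C these thresholds are $5h^3$ and $6h^3$. The cutoff $\chi_1$ equals $1$ on $\mathcal O_5\cap\{r\ge t/2\}$ and is supported in $\mathcal O_6\cap\{r\ge t/4\}$.

By (3), $|(t\partial_t)^iV_{-t}|_j\lesssim t^{1-\gamma}R^\gamma$ for $i\ge1$. The chain rule, (7) and (8) give, at each $P_0=(x_0,y_0)\in\mathcal O_6$,
$$|V_{-t(y)}-V_{-t(y_0)}|_j+|\chi_1J'|_j\lesssim R(\tau/R)^{1-\gamma}(R/\rho)\lesssim R\,\tau/\rho.\tag{9}$$
For $r\ge t/4$ they also give
$$|V_{-t(y)}-U+t^{1-\gamma}r^\gamma\phi|_j\lesssim r(\tau/r)^{1-\gamma+\delta}.\tag{10}$$
In Case B the same bounds hold for $|y|\ge6$ and $r\le6$, with $\rho=1$ and $\tau=\varepsilon$. Where $\chi_0\ne1$ we have $t/r=o(1)$. So $W$ is an $o(1)$-modelled profile on $\mathbb R^n\cap\{R>0\}$. On $\overline D$ we have $r\ge3t/4$, and hence $R\asymp r$.

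### Step 2. The error

We claim that on $\overline D\cap\mathcal O_4$,
$$[\mathcal N(0)-(F,0)]\lesssim r(\tau/r)^{1-\gamma}\min\{r/\rho,(\tau/r)^\delta\}.\tag{11}$$

For the first bound, write $W$ locally as a graph over the exact solution $V_{-t(y_0)}$, and use (8), (9) and Lemma 1.

The second bound follows from the first unless $\tau/r$ is small. In that case (10) and Lemma 1(a) give $W=U\oplus z$ with
$$|z+J|_4\lesssim r(\tau/r)^{1-\gamma+\delta}.$$
The linearization at $U$ sends $-J$ to $(F,0)$. The remaining terms, including the change in $F$ under $\Phi_z$, are quadratic, of size $r(\tau/r)^{2(1-\gamma)}$. This proves (11).

Put $\delta_1=\delta/(1+\delta)$. By a weighted geometric mean, the minimum in (11) is at most $(\tau/\rho)^{\delta_1}$. Choose
$$-\gamma<b<\min\{\tfrac{d-2}2,\ \delta_1-\gamma\},\qquad0<\vartheta<\delta_1-b-\gamma,$$
and set
$$\omega=r(\tau/r)^{1+b}(\tau/\rho)^\vartheta,\qquad\|e\|=\sup\,[e]/\omega .$$
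Then
$$[\mathcal N(0)-(F,0)]\lesssim\omega,\qquad\omega\lesssim\tau,\qquad\sup\omega/r\to0.\tag{12}$$

In Case B, $\omega$ is a constant multiple of $\rho^\lambda(r/\rho)^{-b}$, where $\lambda=a(1+b)-b+(a-1)\vartheta$. We choose $\vartheta$ so that Lemma 11 applies.

### Step 3. An approximate inverse

For $e$ supported in $\overline{\mathcal O_3}$, we construct a linear map $\mathcal P$ satisfying
$$|\mathcal Pe|_{2,\alpha}\lesssim\|e\|\,\omega,\qquad[L\mathcal Pe-e]\le o(1)\|e\|\,\omega\qquad\text{on }\overline D\cap\mathcal O_3.\tag{13}$$
Assume $\|e\|\le1$.

Take a partition of unity $\xi_i$. In Case B it is dyadic in $\rho$. In Case C it has the form $\xi_i=\xi(1/h-i)$. Take slightly larger cutoffs $\tilde\xi_i$, equal to $1$ on $\operatorname{supp}\xi_i$ and with bounded overlap. The $j$-th derivatives of all these functions are $O(\rho^{-j})$. Moreover $r^b\omega$ is comparable to a constant on each support.

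Put $\mathcal P_1e=\sum_i\tilde\xi_i\,\mathcal G(\xi_ie)$. Then $L\mathcal P_1e-e$ consists of the commutators of $L$ with the $\tilde\xi_i$. Lemma 9 gives, on $\overline D\cap\mathcal O_5$,
$$|\mathcal P_1e|_{2,\alpha}\lesssim\omega,\qquad[L\mathcal P_1e-e]\lesssim(r/\rho)\,\omega .$$
In Case C we have $r/\rho\lesssim\varepsilon$ there, so we take $\mathcal P=\mathcal P_1$.

In Case B, let $e'$ be $e-L\mathcal P_1e$ multiplied by a cutoff that equals $1$ near $\overline{\mathcal O_3}$ and is supported in $\mathcal O_4$. Fix $b_0\in(-\gamma,b)$. Then
$$[e']\lesssim\omega_0:=(r/\rho)^{b-b_0}\omega .$$
Let $\chi_\theta$ vanish for $r\le\theta\rho$ and equal $1$ for $r\ge2\theta\rho$, with $|\chi_\theta|_j\lesssim1$ uniformly in $\theta$.

Fix $\theta$. On $\mathcal O_5\cap\{r\ge\theta\rho/2\}$ we have $W=U\oplus z_W$, where $|z_W|_9/r\to0$ as $\varepsilon\to0$. We use $\Phi_{z_W}$ to identify $D$ with $\mathcal C$ there. The two linearized operators then differ by $o(1)$ in scale-invariant norms.

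Apply Lemma 11 with $b_0$ in place of $b$, and put $\mathcal P_2e=\chi_\theta\,\mathcal S(\chi_\theta e')$. Then $|\mathcal P_2e|_{2,\alpha}\lesssim\omega_0\le\omega$, with a constant independent of $\theta$.

Up to $o(1)\omega$, the error $L\mathcal P_2e-e'$ consists of $(\chi_\theta^2-1)e'$ and a commutator with $\chi_\theta$. Both are $O(\omega_0)$ and are supported in $r\lesssim\theta\rho$. So both are $O(\theta^{b-b_0}\omega)$. Letting $\theta\to0$ slowly as $\varepsilon\to0$, the map $\mathcal P=\mathcal P_1+\mathcal P_2$ satisfies (13).

### Step 4. The fixed point

Let $\chi_2$ equal $1$ on $\mathcal O_2$ and be supported in $\mathcal O_{5/2}$. On the Banach space of pairs $e$ supported in $\overline{\mathcal O_3}$ with $\|e\|<\infty$, consider
$$\begin{aligned}\mathcal Te&=\chi_2\big(e-\mathcal N(\mathcal Pe)+(F,0)\big)\\&=\chi_2\Big((e-L\mathcal Pe)-\big(\mathcal N(0)-(F,0)\big)-\mathcal Q(\mathcal Pe)\Big).\end{aligned}$$
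By (12), $\|\mathcal T0\|\le C_1$. By (12), (13) and Lemma 1(b), $\mathcal T$ has Lipschitz constant $o(1)$ on $\{\|e\|\le2C_1\}$. So it has a fixed point $e$. The function $z=\mathcal Pe$ satisfies
$$\mathcal N(z)=(F,0)\ \text{ in }\mathcal O_2,\qquad|z|_{2,\alpha}\lesssim\omega .$$

This is a uniformly elliptic equation with an oblique boundary condition. The Schauder bootstrap gives $|z|_j\le C_jr$ in $\mathcal O_{7/4}$, for $j\le5$ in Case B and for all $j$ in Case C. By interpolation, $|z|_4=o(r)$.

Extend $z$ across $\partial D$, keeping these bounds, and put $u_1=W\oplus z$. On $\mathcal O_{3/2}$ the function $u_1$ is $o(1)$-modelled and satisfies
$$\Delta u_1=F\circ\Phi_z^{-1}\ \text{ on }\{u_1\ge0\},\qquad|\nabla u_1|=1\ \text{ on }\{u_1=0\},\qquad|u_1-U|\lesssim\tau.\tag{14}$$
The last bound follows from $|V_{-t}-U|\lesssim t$, (8) and (12).

### Proof of Theorem B

Here $F=0$ and $\mathcal O_{3/2}\supset B_{3/2}$. By Proposition 8, $u_1^+$ is the unique minimizer in $B_1$. Its free boundary is smooth on $\{R>0\}$, which is the complement of $\{0\}\times K$.

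By (14), $|u_1^+-U^+|\le C\varepsilon\rho^a$. This gives the stated estimate for small $\varepsilon$. It also shows that the blow-up at each point of $\{0\}\times K$ is the non-flat cone $U^+$. These points are therefore singular. ∎

## 7. Proof of Theorem C

We must remove the interior error without disturbing the behaviour at the axis. The next lemma does this by placing sources in the zero phase. It is modelled on the classical Borel–Ritt theorem.

Let $\mathcal F$ be the Fréchet space of functions in $C^\infty(\overline B_2)$ that vanish to infinite order on $\{r=0\}$.

**Lemma 12.** *Let $\Theta\subset\mathbb R^d\setminus\{0\}$ be a nonempty open cone, with $d\ge3$. If $f_\varepsilon\to0$ in $\mathcal F$, there are $g_\varepsilon\to0$ in $\mathcal F$ with $\Delta g_\varepsilon=f_\varepsilon$ outside $\Theta\times\mathbb R^k$.*

*Proof.* The pairs $(f,g)$ satisfying this equation form a closed subspace of $\mathcal F^2$. By the open mapping theorem, it suffices to solve the equation for each single $f\in\mathcal F$.

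*Claim.* Let $P(x)$ be a homogeneous harmonic polynomial of degree $m$, and let $A\in C_c^\infty(\mathbb R^k)$. There is a smooth $w=A(y)P(x)+O(r^{m+1})$ such that $\Delta w$ lies in $\mathcal F$ and vanishes outside $\Theta\times\mathbb R^k$. If $m\ge1$, then $\|w\|_{C^{m-1}}$ can be made arbitrarily small.

Assume the claim. Let $g_0$ be the Newton potential of a smooth compactly supported extension of $f$. Suppose that $g_m=O(r^m)$, and that $\Delta g_m-f$ lies in $\mathcal F$ and vanishes outside $\Theta\times\mathbb R^k$.

Since $\Delta g_m\in\mathcal F$, the Taylor term of $g_m$ of degree $m$ in $x$ is harmonic in $x$. It is thus a finite sum of products $A(y)P(x)$. Subtracting the corresponding functions $w$ gives $g_{m+1}$, with $\|g_{m+1}-g_m\|_{C^{m-1}}\le2^{-m}$ for $m\geq1$. The limit $g$ solves the problem.

*Proof of the claim.* For $\beta\ge0$ let $\mathcal E_\beta$ be the decaying fundamental solution of $-\Delta+\beta^2$ on $\mathbb R^d$. We have $0<\mathcal E_\beta\le\mathcal E_0$, and $\mathcal E_\beta$ depends continuously on $\beta$ in $C^\infty_{\rm loc}(\mathbb R^d\setminus\{0\})$.

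Every polynomial is uniquely a harmonic polynomial plus a multiple of $|x|^2$. For $\psi\in C_c^\infty(\Theta)$, let $T_\beta\psi$ be the harmonic part of the Taylor polynomial of degree at most $m$ of $\mathcal E_\beta*\psi$ at $0$.

The map $T_0$ is onto the harmonic polynomials of degree at most $m$. Otherwise some nonzero harmonic polynomial $q$ would satisfy $q(\partial)\mathcal E_0=0$ on $-\Theta$. By analyticity this would hold on $\mathbb R^d\setminus\{0\}$. Taking Fourier transforms, $|x|^2$ would divide $q$, which is impossible.

Restrict to a finite-dimensional subspace on which $T_0$ is bijective. For $0\le\beta\le\beta_0$ we obtain a continuous family $\psi_\beta$ with $T_\beta\psi_\beta=P$. The functions $w_\beta=\mathcal E_\beta*\psi_\beta$ have uniformly bounded derivatives of every order.

Near $0$ we have $\Delta w_\beta=\beta^2w_\beta$. So a homogeneous Taylor term of $w_\beta$ is harmonic whenever the term two degrees lower vanishes. By induction, $w_\beta=P+O(r^{m+1})$.

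Write $A(y)=\int\hat A(\xi)e^{i\xi\cdot y}d\xi$. For $0<s\le\beta_0$ put $s_\xi=s/(1+|\xi|)$ and
$$w(x,y)=\operatorname{Re}\int\hat A(\xi)\,e^{i\xi\cdot y}\,s_\xi^m\,w_{s_\xi|\xi|}(x/s_\xi)\,d\xi .$$
Since $\hat A$ decays rapidly, the integral converges with all derivatives. We have $w=AP+O(r^{m+1})$, and $\|w\|_{C^{m-1}}\lesssim s$ if $m\ge1$. The Laplacian of each integrand is supported in $\Theta\times\mathbb R^k$ and vanishes near the axis. This proves the claim. ∎

We now finish the proof of Theorem C. Call a family of functions *flat* if $|\nabla^jf|\le C_{j,N}r^N$ for all $j$ and $N$, uniformly in $\varepsilon$. Suppose each derivative is bounded by some power of $1/r$. Then, by interpolation, it suffices to check flatness for $j=0$.

**Cutting off.** Take $u_1$ from Case C. Let $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Put
$$u_2=U+\chi(r/h^3)(u_1-U),$$
with $u_2=U$ where $h=0$.

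On $\mathcal O_2$ we have $r/\rho\lesssim r^{1/3}$, so $F$ is flat by (8). Where $r\asymp h^3$, (14) gives $|u_1-U|\lesssim e^{-1/h}\le e^{-cr^{-1/3}}$, so $u_1-U$ is flat there. Consequently:

- $u_2$ is $o(1)$-modelled, and $|u_2|_j\le C_jR$ for all $j$;
- $\Delta u_2$ is flat on $\{u_2\ge0\}$;
- $|\nabla u_2|-1=O(r^N)$ on $\{u_2=0\}$ for every $N$.

**Making the function harmonic.** Let $\hat\chi=1$ on $[-1,\infty)$ and $\hat\chi=0$ on $(-\infty,-2]$. For a small fixed $c>0$, put
$$f_\varepsilon=\hat\chi\big(u_2/(cr^2)\big)\,\Delta u_2\quad\text{on }\overline B_2 .$$
Each point of its support lies within $O(r^2)$ of $\{u_2\ge0\}$. Taylor's formula of order $N$ from the nearest such point has remainder $O(r^{-1-N}r^{2N})$. Hence $f_\varepsilon$ is flat.

For $r\ge\varepsilon^3$ we have $u_2=U$. Since $U$ is harmonic near $\overline\Omega$ and $c$ is small, $f_\varepsilon=0$ there. Therefore $f_\varepsilon\to0$ in $\mathcal F$.

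Choose $\Theta$ with $\overline\Theta\setminus\{0\}\subset\{U<0\}$. Take $g_\varepsilon$ from Lemma 12 and set
$$u=u_2-g_\varepsilon .$$
Then $u$ is $o(1)$-modelled. On $\Theta$ we have $V_{-t}\le-c'R$ uniformly in $t$, so $u<0$ on $\Theta\times\mathbb R^k$. Since $|g_\varepsilon|\le o(1)r^2$, we also have $\{u\ge0\}\subset\{u_2\ge-cr^2\}$. Hence, away from the axis,
$$\Delta u=\Delta u_2-f_\varepsilon=0\quad\text{on }\{u\ge0\}.$$

**The weight.** Since $u-u_2$ is flat, $|\nabla u|-1=O(r^N)$ on $\{u=0\}$ for every $N$. Let $\pi$ be the nearest-point projection onto $\{u=0\}$. For small $c$ it is smooth on $B_{7/4}\cap\{|u|\le cr\}\cap\{r>0\}$, with scale-invariant bounds. Define in $B_{7/4}$
$$Q=1+\chi\big(|u|/(cr)\big)\big(|\nabla u|\circ\pi-1\big).$$

The family $Q-1$ is flat, so $Q$ extends smoothly across the axis. Away from the axis $u\to U$ smoothly, and so $Q\to1$ smoothly there. Together with uniform flatness, this gives $Q\to1$ in $C^\infty(B_{7/4})$. We cut off $Q-1$ outside $B_{3/2}$ to define $Q$ on $\mathbb R^n$.

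Now $u$ solves (1) in $B_{3/2}\cap\{R>0\}$. For small $\varepsilon$, Proposition 8 shows that $u^+$ is the unique minimizer of $E_Q$ in $B_1$. Its free boundary is smooth on $\{R>0\}$, the complement of $\{0\}\times K$.

Finally, $|u-U|\lesssim t+|g_\varepsilon|$, and the right side vanishes to infinite order on $\{0\}\times K$. So the blow-up at every point of $(\{0\}\times K)\cap B_1$ is $U^+$, and all these points are singular. ∎
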